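\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\Zl}{\overline{\mathbf Z}_\ell}
\newcommand{\Fl}{\overline{\mathbf F}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
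\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sX}{\mathscr X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hG}{\widehat G}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cotimes}{\mathbin{\widehat\otimes}}
\newcommand{\reg}{1_{\mathrm{reg}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}
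\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\vol}{vol}

\title{The $\ell\neq p$ Breuil--M\'ezard conjecture for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a $p$-adic field and let $\ell\neq p$. Shotton showed that congruences modulo $\ell$ between representations of $\GL_N(\cO_F)$ force linear relations among the special fibers of the components of the moduli space of L-parameters. We formulate this Breuil--M\'ezard statement for quasi-split reductive groups. We prove it for symplectic, special orthogonal, unitary and special linear groups, for every odd $\ell$, every $p$, every compact open subgroup, and arbitrary ramification (up to outer automorphism for $\SO_{2n}$). For the first three families we also prove a converse: every relation among the special fibers comes from a congruence.
\end{abstract}

\maketitle

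\section{Introduction}

Let $F$ be a finite extension of $\bQ_p$ with residue cardinality $q$, let $\ell\neq p$ be a prime, and let $G$ be a quasi-split connected reductive $F$-group. The L-parameters $W_F\to{}^LG$ form a flat $\bZ_\ell$-scheme $\sX_G$ of pure relative dimension $\dim G$, with reduced generic fiber \cite{DHKM}. If $C$ and $D$ are irreducible components of its geometric generic and special fibers, let $m(C,D)$ be the multiplicity of $D$ in the special fiber of the closure $\ov C$. These integers define the specialization map on top-dimensional cycles,
\[
\spe\colon Z(\sX_{G,\Ql})\to Z(\sX_{G,\Fl}),\qquad [C]\mapsto\sum_D m(C,D)[D].
\]
For $G=\GL_N$ and $\ell$ odd, Shotton \cite{Sho18} found a representation-theoretic constraint on this map. To a representation of $\GL_N(\cO_F)$ he attached a cycle, which records its multiplicities in generic representations of $\GL_N(F)$. He proved that the specialization of this cycle depends only on the reduction of the representation modulo $\ell$.

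For other groups, the multiplicities along tame components with regular inertia were studied by Shotton \cite{Sho24} and Cotner \cite{Cot}. The latter found new multiplicities coming from inseparable isogenies, and pointed out that there was no formulation of Shotton's conjecture for groups other than $\GL_N$. The next example suggests one.

\begin{example}\label{ex:sl}
Let $G=\SL_\ell$ with $\ell$ odd and $q\equiv1\pmod\ell$. Let $C_{\mathrm{St}}$ be the Steinberg component, and let $D$ be the tame component on which a generator of inertia is generically regular unipotent. Since $\SL_\ell\to\hG=\PGL_\ell$ is not \'etale, \cite[Theorem 1.6]{Cot} gives $m(C_{\mathrm{St}},D)=\ell$.

Let $\omega$ be a character of $\cO_F^\times$ of order $\ell$. The character $\chi=(1,\omega,\dots,\omega^{\ell-1})$ of an Iwahori subgroup is congruent to the trivial one. The trivial character occurs once in the Steinberg representation, whereas $\chi$ occurs $\ell$ times in the associated principal series. If $C_\chi$ is the component of these principal series, one therefore expects $m(C_{\mathrm{St}},D)=\ell\cdot m(C_\chi,D)$, which accounts for the factor $\ell$. Some of these principal series split into $\ell$ pieces, each containing $\chi$ once. So the count must be made in a whole L-packet, and not in one generic member.
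\end{example}

Suppose that the tempered L-packets of $G$ are available. For a tempered parameter $\phi$, let $\Pi_\phi$ be the sum of the members of its packet, each counted with the dimension of the associated representation of the component group. Every component $C$ contains a tempered parameter $\phi$, and the restriction of $\Pi_\phi$ to a compact open subgroup $K\subset G(F)$ depends only on $C$ (Lemma~\ref{lem:components}). We denote it by $\Pi_C$. Let $R(K)$ and $\ov R(K)$ be the Grothendieck groups of finite-dimensional smooth representations over $\Ql$ and $\Fl$, let $\red\colon R(K)\to\ov R(K)$ be the reduction map, and define
\[
\cyc\colon R(K)\to Z(\sX_{G,\Ql}),\qquad \cyc(\sigma)=\sum_C\dim\Hom_K(\sigma,\Pi_C)\,[C].
\]

\begin{conj}\label{conj}
For every compact open subgroup $K\subset G(F)$ there is a unique homomorphism $\ov\cyc\colon\ov R(K)\to Z(\sX_{G,\Fl})$ such that
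\[
\spe\circ\cyc=\ov\cyc\circ\red.
\]
It sends the class of every representation to an effective cycle.
\end{conj}

By a \emph{classical group} we mean a quasi-split group $\Sp_{2n}$, $\SO_{2n+1}$, $\SO_{2n}$ or $\U_N$. The last is attached to a quadratic \'etale algebra, so $\GL_N$ is included. We use the packets of Arthur \cite{Art13} and Mok \cite{Mok}. For $\SO_{2n}$ these are sets of orbits $\{\pi,\pi'\}$ under the outer automorphism. In that case we let $\Pi_\phi$ be the sum of $\pi\oplus\pi'$ over the orbits in the packet, and we read Conjecture~\ref{conj} with this symmetrized definition.

\begin{theorem}[Corollaries~\ref{cor:bm} and \ref{cor:sl}]\label{thm:main}
Conjecture~\ref{conj} holds if $\ell$ is odd and $G$ is a classical group or $\SL_N$.
\end{theorem}

There is no hypothesis on $p$, on the ramification of $G$ or of the parameters, or on the size of $\ell$ relative to $N$. In terms of characters, the identity in the conjecture says that for each $D$ the stable distribution
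\[
\Theta_D=\sum_C m(C,D)\tr\Pi_C
\]
vanishes at every compact element whose pro-order is divisible by $\ell$.

The proof rests on an exact count of automorphic forms. We realize a general point of $D$ as a local component of a global residual representation. Among its lifts with fixed behavior at the other places, the number whose local component lies on $C$ turns out to be $e\cdot m(C,D)$, with $e$ independent of $C$. Each lift contributes a full local packet to a space of automorphic forms on a definite group. That space has an integral structure which is projective over $K$, and the theorem follows.

\subsection{The converse}

Theorem~\ref{thm:main} produces relations among the cycles $\spe[C]$. Our second result says that there are no others.

\begin{theorem}[Section~\ref{ss:converse}]\label{thm:converse}
Let $\ell$ be odd, and let $G$ be $\Sp_{2n}$, $\SO_{2n+1}$, or the quasi-split unitary group of a quadratic field extension. Let $Z\in Z(\sX_{G,\Ql})$.
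\begin{enumerate}
\item Some nonzero multiple of $Z$ equals $\sum_i\cyc(\sigma_i)$ for finitely many compact open subgroups $K_i$ and elements $\sigma_i\in R(K_i)$.
\item We have $\spe(Z)=0$ if and only if this can be achieved with $\red(\sigma_i)=0$ for all $i$.
\end{enumerate}
The same holds for $\SO_{2n}$, $n\geq2$, if $Z$ is invariant under the outer automorphism.
\end{theorem}

Thus the kernel of specialization is determined by the representation theory of $G(F)$. It also follows that the cycle attached to a modular representation carries the same information as the stable orbital integrals of its Brauer character (Corollary~\ref{cor:brauer}). The proof compares two numbers. Explicit degenerations of parameters give a lower bound for the number of independent distributions $\Theta_D$. The classification of the modular representations of $\GL_N$ gives an upper bound, through twisted endoscopy. The two bounds agree.

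\subsection{Earlier work}

Besides the papers above, there is a local proof of Shotton's theorem in tame cases \cite{Sho22}, and Dotto \cite{Dot} treats the unit groups of division algebras. Conjecture~\ref{conj} is what one would expect from the generic ranks of the integral coherent sheaves predicted in \cite{Zhu20,FS}. With $\Ql$-coefficients, Zhu \cite{Zhu25} has established the categorical correspondence in depth zero for unramified groups. We do not use categorical methods.

Shotton's proof uses patching, following ideas of Kisin \cite{Kis09} and Emerton--Gee \cite{EG}. Here patching enters only through published theorems about $\GL_N$. Our globalization adapts those of \cite{Cal,EG} and the induction trick of \cite{BLGGT}. The idea of playing a presentation of a deformation ring against its finiteness is due to B\"ockle and Khare--Wintenberger \cite{KW}. The use of Brauer characters of $p$-adic groups in Section~\ref{sec:converse} is modeled on Dat \cite{Dat}.

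Like the definition of the packets, our proofs depend on the endoscopic classification. For the results on which that classification was originally conditional, see \cite{AGIKMS,HD}. We do not treat $\ell=2$ or exceptional groups.

Section~\ref{sec:prelim} contains two preliminary lemmas, and Section~\ref{sec:cyc} constructs the cycle map. We count Galois representations in Section~\ref{sec:galois}, prove Theorem~\ref{thm:main} in Section~\ref{sec:aut}, and prove Theorem~\ref{thm:converse} in Section~\ref{sec:converse}.

\subsection{Notation and conventions}

From now on $\ell$ is odd. We fix an isomorphism $\Ql\cong\bC$ and use it without mention; in particular it selects square roots of positive rational numbers.

We write $E$ for a finite extension of $\bQ_\ell$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge it as needed, so that the finitely many components under consideration are geometrically irreducible.

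The absolute Galois group of a field $L$ is $\Gamma_L$, and $\eps$ is the $\ell$-adic cyclotomic character. For classical $G$, we let $N$ be the dimension of the standard representation of $\hG$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Commutative algebra}

The following lemma converts multiplicities into numbers of points. It needs no Cohen--Macaulay hypothesis.

\begin{lemma}\label{lem:count}
Let $\sX$ be a flat $\cO$-scheme of finite type and pure relative dimension $d$. Let $x\in\sX(k)$ lie on exactly one component $D$ of $\sX_k$, and let $R_x$ be the completed local ring at $x$. Let $A$ be a complete noetherian local flat $\cO$-algebra with residue field $k$, equidimensional of dimension $a+1$. Suppose that $f=(f_1,\dots,f_{a+d})$ is a sequence in the maximal ideal of $R_x\cotimes A$ such that $Q=(R_x\cotimes A)/(f)$ is finite over $\cO$ and $Q[1/\ell]$ is reduced.

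Then there is an integer $e\geq1$ such that, for every component $C$ of $\sX_E$, exactly $e\cdot m(C,D)$ of the $\Ql$-points of $Q$ lie over $C$.
\end{lemma}

\begin{proof}
If $x\notin\ov C$ then both numbers are zero. Otherwise let $R_C$ be the quotient of $R_x$ defined by $\ov C$. The ring $B=R_C\cotimes A$ is $\cO$-flat and equidimensional of dimension $a+d+1$. The Koszul complex of $f$ on $B$ has $\cO$-finite homology, so its Euler characteristics over $E$ and over $k$ agree.

If $\mathfrak p$ is a maximal ideal of $B[1/\ell]$ containing $f$, then $B_{\mathfrak p}$ has dimension $a+d$ and its maximal ideal is generated by $f$. Thus $f$ is a regular sequence in $B_{\mathfrak p}$, and the Euler characteristic over $E$ is the number of points over $C$.

For a finite module $Y$ over the local ring of $\sX_k$ at $x$, let $\chi(Y)$ be the Euler characteristic of the Koszul complex of $f$ on $\widehat Y\cotimes_k A/\varpi$. This function is additive. By Serre's theorem \cite[Chapter IV, \S A.3]{Ser}, it is zero if $\dim Y<d$ and positive if $\dim Y=d$. Hence $\chi(Y)$ is $e$ times the length of $Y$ at the generic point of $D$, where $e$ is its value on the local ring of $D_{\mathrm{red}}$. Take $Y$ to be the local ring of $\ov C_k$.
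\end{proof}

\subsection{Adequate subgroups}

Let $V$ be a finite-dimensional $\Fl$-vector space. A finite subgroup $H\subset\GL(V)$ is \emph{adequate} \cite[Definition 2.20]{Tho17} if its semisimple elements span $\End V$ and $H^1(H,\Fl)=H^1(H,\End V/\Fl)=0$. This definition allows $\ell$ to divide $\dim V$. Results of the following kind are due to Guralnick, Herzig and Tiep \cite{GHT}; we include the short proof.

\begin{lemma}\label{lem:adequate}
Let $\bH\subset\GL(V)$ be a smooth closed subgroup acting irreducibly. Suppose that $\bH^0$ is reductive, that $\pi_0(\bH)$ has order prime to $\ell$, and that $V$ is a direct sum of simple Weyl modules for $\bH^0$. Then $\bH(k_0)$ is adequate for every finite field $k_0$ containing a suitable fixed one.
\end{lemma}

\begin{proof}
The semisimple elements are dense in $\bH$, so they span $\End V$ by Burnside's theorem. Finitely many of them suffice.

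Let $\bH'$ be the simply connected cover of the derived group of $\bH^0$, and put $H'=\bH'(k_0)$. The kernel and cokernel of $H'\to\bH(k_0)$ have order prime to $\ell$, so it is enough to prove the vanishing statements for $H'$. For large $k_0$ this group is perfect with trivial Schur multiplier \cite{Ste}, so $H^1(H',\Fl)=H^2(H',\Fl)=0$. Since $\ell$ is odd, \cite[Theorem 7.1]{CPSK} gives $H^1(H',\End V)=\mathrm{Ext}^1_{\bH'}(V,V)$ for large $k_0$. This vanishes because $V$ is both a sum of Weyl modules and a sum of dual Weyl modules. The long exact sequence finishes the proof.
\end{proof}

\section{The cycle map}\label{sec:cyc}

\subsection{Components}

The scheme $\sX_G$ is a disjoint union of affine schemes of finite type, and its completed local ring at a $k$-point is the framed deformation ring of the corresponding representation of $\Gamma_F$ \cite[Theorem 4.1]{DHKM}. A point $x\in\sX_G(\Ql)$ has a Weil--Deligne parameter, whose Frobenius semisimplification gives $\phi_x\colon W_F\times\SL_2\to{}^LG$. We call $x$ \emph{tempered} if $\phi_x(W_F)$ is bounded. The following is a variant of the descriptions of components in \cite{DHKM,Sho24}.

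\begin{lemma}\label{lem:components}
Every tempered point lies on a unique component of $\sX_{G,\Ql}$, and every component $C$ contains a tempered point. There are a Levi subgroup $M\subset G$, a bounded discrete parameter $\phi_M$ for $M$, and a dense open $C^\circ\subset C$ containing all tempered points of $C$, such that the $\phi_x$ with $x\in C^\circ$ are, up to conjugacy, the unramified twists of $\phi_M$.
\end{lemma}

\begin{proof}
If $x$ is tempered then $\hg$ is pure of weight zero, so $H^2(W_F,\hg)=H^0(W_F,\hg(1))^\vee=0$ and $x$ is a smooth point.

Stratify the space of Weil--Deligne parameters $(r,\mathsf N)$ by the conjugacy class of $(r|_{I_F},\mathsf N)$. This stratification is locally finite. A stratum has the form $\hG\times^ZY$, where $Z$ is the centralizer of $(r|_{I_F},\mathsf N)$ and $Y$ is the $Z$-torsor of possible Frobenius elements. It is therefore smooth of pure dimension $\dim G$. So each $C$ is the closure of a unique connected component $C^\circ$ of a stratum, and a smooth point of $\sX_{G,\Ql}$ on $C$ lies in $C^\circ$.

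Complete $\mathsf N$ to a homomorphism from $\SL_2$ commuting with $r(I_F)$, and let $H$ be the centralizer of $I_F\times\SL_2$, a Levi factor of $Z$. Up to conjugacy, the $\phi_x$ with $x\in C^\circ$ are obtained by sending Frobenius to the semisimple elements of one coset $H^0\Phi$. A power of $\Phi$ lies in $H$, so we may choose $\Phi$ of finite order. This gives a tempered parameter. If $T$ is a maximal torus of the centralizer of $\Phi$ in $H^0$, then every semisimple element of $H^0\Phi$ is conjugate into $T\Phi$. Take ${}^LM$ to be the centralizer of $T$.
\end{proof}

For tempered $x\in C$, the representation $\Pi_{\phi_x}$ is parabolically induced from an unramified twist of $\Pi_{\phi_M}$. Its restriction to a compact open subgroup is therefore independent of $x$, by the Mackey formula. Moreover a Levi subgroup has, up to twist, only finitely many discrete series with vectors fixed by a given open subgroup. So $\cyc(\sigma)$ is a well-defined finite sum.

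\subsection{Characters}

An element is \emph{compact} if it lies in a compact subgroup. A compact element is \emph{$\ell$-regular} if its pro-order is prime to $\ell$, and \emph{$\ell$-singular} otherwise. These conditions can be read off from the eigenvalues in a faithful representation: they must be units, and one looks at the orders of their residues. So they define open and closed subsets which are invariant under stable conjugacy. Let $\reg$ be the characteristic function of the set of $\ell$-regular elements.

Let $\Theta_C$ be the character of $\Pi_C$, a distribution on the set of compact elements, and let $\Theta_D=\sum_Cm(C,D)\Theta_C$. For $\sigma\in R(K)$ put $f_\sigma=\vol(K)^{-1}\tr\sigma^\vee$, extended by zero to $G(F)$. Then
\begin{equation}\label{eq:cyc}
\cyc(\sigma)=\sum_C\Theta_C(f_\sigma)[C],\qquad\spe(\cyc(\sigma))=\sum_D\Theta_D(f_\sigma)[D].
\end{equation}

\begin{lemma}\label{lem:span}
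Work modulo test functions killed by all invariant distributions. As $K$ varies, the $f_\sigma$ span the test functions supported on compact elements. Those with $\red(\sigma)=0$ span the test functions supported on $\ell$-singular elements.
\end{lemma}

\begin{proof}
A test function supported on compact elements is a sum of restrictions of itself to disjoint open sets, each contained in a compact open subgroup $K$. Average each term under $K$-conjugation. It remains to recall that, by Brauer theory, $\ker(\red)\otimes\bC$ is the space of locally constant class functions on $K$ which vanish on $\ell$-regular elements.
\end{proof}

In particular, $\spe\circ\cyc$ factors through $\red$ for all $K$ if and only if every $\Theta_D$ vanishes on the $\ell$-singular elements.

\section{Counting Galois representations}\label{sec:galois}

In this section and the next, $G$ is a nontrivial classical group other than $\SO_2$. This loses nothing, since $\SO_2$ is a group $\U_1$.

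\subsection{Results on general linear groups}

We use the terminology of \cite[\S2.1]{BLGGT}, and we need the following four theorems.

\begin{enumerate}[label=(G\arabic*)]
\item A regular algebraic cuspidal polarizable representation $\pi$ of $\GL_m$ over a totally real or CM field is essentially tempered at every finite place. It has a de Rham $\ell$-adic Galois representation, with the expected Hodge--Tate weights, which satisfies local-global compatibility at every finite place up to Frobenius semisimplification \cite[Theorem 2.1.1]{BLGGT}, \cite{Car12,Car14}.

\item Let $L$ be totally real and let $\ov r\colon\Gamma_L\to\GSp_m(\Fl)$ be continuous with multiplier $\ov\eps^{1-m}$. Then $\ov r$ becomes ordinarily automorphic over a totally real Galois extension of $L$, which may be taken linearly disjoint from any given finite extension \cite[Theorem 3.1.2]{BLGGT}.

\item Let $M$ be an imaginary CM field with $\zeta_\ell\notin M$. Let $\ov r$ be the residual representation of an ordinary $\pi$ as in (G1), and suppose that $\ov r(\Gamma_{M(\zeta_\ell)})$ is adequate. Fix a regular weight, a de Rham lift of the multiplier, and a finite set of places split over $M^+$ which contains those above $\ell$ and those where the data ramify. Consider the polarized deformations which are unramified outside this set and semistable ordinary of the given weight above $\ell$. Their universal ring is finite over $\cO$, and its $\Ql$-points are automorphic \cite[Theorems 9.1 and 10.2]{Tho12}, \cite[\S7]{Tho17}.

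\item If $r$ is attached to $\pi$ as in (G1) over a CM field $M$, and $r|_{\Gamma_{M(\zeta_{\ell^\infty})}}$ is irreducible, then $H^1_f(M^+,\ad r)=0$ \cite[Theorem 1]{Tho22}.
\end{enumerate}

\subsection{Globalization}\label{ss:glob}

Choose a totally real field $L_0$ of even degree with a place $v$ such that $L_{0,v}=F$. Choose an $L_0$-group $\bG$ of the same type as $G$ which is compact at all real places, quasi-split at all finite places, split above $\ell$, and equal to $G$ at $v$.

To do this for $\SO_{2n}$ (resp.\ $\U_N$), first choose by weak approximation a quadratic character $\eta$ which is prescribed at $v$, trivial above $\ell$, and of sign $(-1)^n$ (resp.\ $-1$) at the real places. In the other cases put $\eta=1$. A totally definite quadratic, hermitian or quaternionic hermitian space with the required finite invariants then exists, because the number of real places is even.

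Let $M_0/L_0$ be a CM quadratic extension, split above $\ell$ and not contained in $L_0(\zeta_\ell)$. In the unitary case we arrange that $M_0$ is the field cut out by $\eta$. For a totally real extension $L/L_0$ we write $M=LM_0$.

Put $h=(h_1,\dots,h_N)=(\frac{N-1}2,\frac{N-3}2,\dots,\frac{1-N}2)$, except for $\SO_{2n}$, where we put $h=(n,\dots,1,-1,\dots,-n)$. The $h_i$ are distinct. Define $w\in\{0,1\}$ by $h_i\in\frac w2+\bZ$.

We take ${}^L\bG$ to be $\SO_N$, $\Sp_N$, $\mathrm O_N$ or $\GL_N\rtimes\Gal(M_0/L_0)$. Let $\cH={}^L\bG$ if $w=0$, and let $\cH=(\GL_1\times{}^L\bG)/\mu_2$ if $w=1$. The group $\cH/\hG$ is commutative. Let $\mu\colon\Gamma_{L_0}\to(\cH/\hG)(\bZ_\ell)$ be given by $\eta$ on the component group and, if $w=1$, by $\eps^{-1}$ on $\GL_1/\mu_2\cong\GL_1$. An \emph{$\cH$-parameter} is a continuous homomorphism $\rho$ from a Galois group to $\cH$ which lifts $\mu$. At a finite place $u\nmid\ell$, twisting by the unramified character $\eps^{w/2}$ identifies $\cH$-parameters with L-parameters for $\bG_u$.

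The standard representation turns a global $\cH$-parameter $\rho$ into an $N$-dimensional representation $r(\rho)$ of $\Gamma_L$, or of $\Gamma_M$ in the unitary case. Over $M$ we always have $r(\rho)^c\cong r(\rho)^\vee\eps^{-w}$. Put $d=\dim\hG$, and let $d_+$ be the number of positive roots. We say that $\rho$ is \emph{odd} if each complex conjugation has a fixed space of dimension $d_+$ on $\hg$. Involutions with this property which lift $\mu(c)$ exist in each case:
\begin{itemize}
\item for $\Sp_N$, an involution with multiplier $-1$;
\item for $\SO_N$ and $\mathrm O_N$, one whose two eigenspaces have dimensions differing by at most $1$;
\item in the unitary case, one acting on $\GL_N$ by inverse transpose.
\end{itemize}
In every case the resulting pairing between $r(\rho)$ and $r(\rho)^c$ is symmetric.

At a place above $\ell$, we call $\rho$ \emph{ordinary} if $r(\rho)$ is crystalline and has an invariant full flag whose $i$th graded piece is an unramified twist of $\eps^{h_i-w/2}$. The sum of these characters is an example.

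By \cite[Lemma A.2.5]{BLGGT} there is a character $\psi\colon\Gamma_{M_0}\to\cO^\times$ with the following properties.
\begin{itemize}
\item We have $\psi\psi^c=\eps^{w+1-2N}$.
\item At one place of each conjugate pair above $\ell$, it agrees on inertia with $\eps^{-10N}$.
\item The ratio $\ov\psi/\ov\psi{}^c$ is ramified at some split place $u_0\nmid\ell$ where $\eta$ is unramified.
\end{itemize}
For an odd $\cH$-parameter $\rho$ of $\Gamma_L$, put
\[
I(\rho)=\Ind_{\Gamma_M}^{\Gamma_L}(r(\rho)\otimes\psi).
\]
The symmetric pairing $\langle\,,\rangle$ gives an alternating form $B$ on $I(\rho)$ with multiplier $\eps^{1-2N}$: make the two summands isotropic and put $B(x,cy)=\langle x,y\rangle$. If $\rho$ is ordinary, then $I(\rho)$ is crystalline and ordinary of a fixed regular weight.

Let $L'/L_0$ be generated by $M_0$, $\zeta_\ell$, and the fields cut out by $\eta$, $\ov\psi$ and $\ov\psi{}^c$. Its Galois group $\Delta$ has order prime to $\ell$. Using $\ov\mu$, form the algebraic group
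\[
\bJ=\cH\times_{\cH/\hG}\Delta
\]
in characteristic $\ell$. It is an extension of $\Delta$ by $\hG$, and the recipe for $I$ defines a $2N$-dimensional representation of it. Let $\bH\subset\GL_{2N}$ be the image of the part of $\bJ$ lying over $\Gal(L'/L_0(\zeta_\ell))$.

We have $\bH^0=\hG$, acting on each of the two summands by the standard representation or its dual. Inertia at $u_0$ provides an element of $\bH$ acting on the summands by distinct scalars. Since $M_0\not\subset L_0(\zeta_\ell)$, some element of $\bH$ exchanges them. Thus $\bH$ satisfies the hypotheses of Lemma~\ref{lem:adequate}.

\begin{prop}\label{prop:glob}
Let $x\in\sX_G(\Fl)$. There are a finite field $k_0$, a totally real extension $L/L_0$ with a place above $v$ (again called $v$) such that $L_v=F$, an odd $\cH$-parameter $\ov\rho\colon\Gamma_L\to\cH(k_0)$, and a totally real solvable Galois extension $L_2/L$, with the following properties.
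\begin{enumerate}
\item At $v$, the parameter $\ov\rho$ corresponds to $x$. At each place above $\ell$ it has an ordinary lift.
\item The map $\Gamma_{L_2}\to\bJ(k_0)$ is surjective, $\bH(k_0)$ is adequate, and the commutator subgroup of $\hG(k_0)$ is absolutely irreducible on the standard representation.
\item The representation $I(\ov\rho)|_{\Gamma_{L_2}}$ is ordinarily automorphic.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $k_0$ large enough that all the data are defined over it and the last two assertions of (2) hold. Prescribe local $\cH$-parameters over $k_0$ as follows: $x$ at $v$, the reduction of $\bigoplus_i\eps^{h_i-w/2}$ above $\ell$, and an odd involution at each real place.

By \cite[Proposition 3.2]{Cal}, which rests on a theorem of Moret-Bailly, there is a finite extension of $L_0$ in which all these places split completely, and a homomorphism $\ov\rho$ from its Galois group to $\cH(k_0)$ with the prescribed local restrictions up to conjugacy. Moreover we may require the induced map to $\cH(k_0)\times\Delta$ to be surjective. Let $L_1$ be the fixed field of the preimage of the normal subgroup $\bJ(k_0)$. The local parameters lift $\ov\mu$, so the chosen places split completely in $L_1$. Thus $L_1$ is totally real, $\ov\rho|_{\Gamma_{L_1}}$ is an $\cH$-parameter, and $\Gamma_{L_1}\to\bJ(k_0)$ is surjective.

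Apply (G2) to $I(\ov\rho)$, avoiding the field cut out by this surjection. This gives a Galois extension $L_2/L_1$. Let $L$ be the fixed field of a decomposition group above $v$, which is solvable. Finally, conjugate $\ov\rho$ so that it equals $x$ at the chosen place.
\end{proof}

\subsection{Deformation rings}\label{ss:def}

Fix data as in Proposition~\ref{prop:glob}. Let $S_\ell$ be the set of places of $L$ above $\ell$. Let $S=\{v\}\sqcup S_\ell\sqcup S'$ be a finite set of finite places, with $S'\neq\emptyset$, outside which $\ov\rho$, $\psi$, $M$ and $\bG$ are unramified.

The trace form on $\hg$ is nondegenerate, and $\Gamma_{L(\zeta_\ell)}$ has no invariants in $\hg$. Indeed, an invariant is a scalar matrix by Schur's lemma. Nonzero scalars lie in $\hg$ only in the unitary case, where Galois acts on them through $\eta$. Hence
\begin{equation}\label{eq:h0}
H^0(\Gamma_L,\hg)=H^0(\Gamma_L,\hg^\vee(1))=0.
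\end{equation}

Let $R$ be the universal ring for deformations of $\ov\rho$ as an $\cH$-parameter unramified outside $S$. Let $R_u$ be the framed deformation ring at $u\in S$, and let $R^{\mathrm{loc}}=\widehat\bigotimes_{u\in S}R_u$.

\begin{lemma}\label{lem:present}
There is a presentation $R\cong R^{\mathrm{loc}}[[t_1,\dots,t_g]]/(f_1,\dots,f_s)$ with $s=g+|S|d+[L:\bQ]d_+$.
\end{lemma}

\begin{proof}
This is the usual obstruction calculation \cite[\S4.1]{Kis07}, \cite[\S4]{BG}. Let $\lambda^i$ be the restriction map $H^i(\Gamma_{L,S},\hg)\to\bigoplus_{u\in S}H^i(\Gamma_{L_u},\hg)$. The deformation ring with framings at $S$ can be presented over $R^{\mathrm{loc}}$ with $g=\dim\ker\lambda^1+\sum_uh^0(\Gamma_{L_u},\hg)$ generators and $\dim\operatorname{coker}\lambda^1+\dim\ker\lambda^2$ relations, some of which may be zero.

By \eqref{eq:h0} and Poitou--Tate duality, $\lambda^2$ is surjective. The Euler characteristic formulas and oddness then show that the number of generators minus the number of relations is
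\[
[L:\bQ](d-d_+)-[L:\bQ]d=-[L:\bQ]d_+.
\]
The framed ring is a power series ring over $R$ in $|S|d$ variables, which we set to zero.
\end{proof}

For $u\in S_\ell$, let $R_u^{\mathrm{ord}}$ be the reduced $\cO$-flat quotient of $R_u$ whose $\Ql$-points are the ordinary lifts. A crystalline lifting ring of regular Hodge type is equidimensional of relative dimension $d+[L_u:\bQ_\ell]d_+$ \cite[Theorem A]{BG}. The ordinary locus is open and closed in its generic fiber, as follows from the case of $\GL_N$ \cite[\S3.3]{Ger}. Thus $R_u^{\mathrm{ord}}$ exists and is equidimensional of this relative dimension. It is nonzero by Proposition~\ref{prop:glob}(1). Let $Q$ be the quotient of $R$ obtained by imposing $R_u^{\mathrm{ord}}$ for every $u\in S_\ell$.

Consider cuspidal self-dual representations $\pi$ of $\GL_N(\bA_L)$, or conjugate self-dual ones of $\GL_N(\bA_M)$ in the unitary case, with infinitesimal character $h$ at every infinite place. Normalize the Galois representation $r_\pi$ so that it corresponds locally to $\pi|\det|^{-w/2}$. Let $\cA$ be the set of such $\pi$ which are unramified outside $\{v\}\cup S'$, and for which $r_\pi$ is ordinary above $\ell$ and lifts $r(\ov\rho)$.

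\begin{prop}\label{prop:points}
The ring $Q$ is finite over $\cO$, and $Q[1/\ell]$ is reduced. The relation $r(\rho)\cong r_\pi$ defines a bijection between the $\Ql$-points of $Q$ and $\cA$.
\end{prop}

\begin{proof}
Since $r(\ov\rho)$ is absolutely irreducible, a self-duality with multiplier $\eps^{-w}$ on a lift of it (conjugate, in the unitary case) is unique up to a scalar. As $\ell$ is odd, its sign is that of its reduction. In the orthogonal cases the determinant is likewise determined by its reduction. By Hensel's lemma, $\rho\mapsto r(\rho)$ therefore identifies the deformations of $\ov\rho$ with the deformations of $r(\ov\rho)$ which admit such a self-duality. In particular, $R$ is topologically generated by traces of $r(\rho^{\mathrm{univ}})$, and $\cA$ injects into the set of points of $Q$.

Choose a CM quadratic extension $M_2/L_2$ which is linearly disjoint from the field cut out by $\Gamma_{L_2}\to\bJ(k_0)$. We take it to be split above $S$ and at the ramified places of an ordinary automorphic lift of $I(\ov\rho)|_{\Gamma_{L_2}}$. Then $\zeta_\ell\notin M_2$, and the image of $\Gamma_{M_2(\zeta_\ell)}$ under $I(\ov\rho)$ is $\bH(k_0)$. So (G3) applies; let $R'$ be the ring which it shows to be finite.

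The representation $I(\rho^{\mathrm{univ}})|_{\Gamma_{M_2}}$ gives a map $R'\to Q$. Here the conditions above $\ell$ can be checked on $\Ql$-points of the rings $R_u^{\mathrm{ord}}$, which are reduced and flat. Over $Q/\fm_{R'}Q$, the representation $r(\rho^{\mathrm{univ}})$ has finite image. Its traces modulo any prime therefore lie in a finite field. Since the traces generate, $Q/\fm_{R'}Q$ is artinian. So $Q$ is finite over $R'$, and hence over $\cO$.

Let $\rho$ be a $\Ql$-point of $Q$. By (G3), $I(\rho)|_{\Gamma_{M_2}}$ is automorphic. Automorphy of irreducible polarized representations descends along solvable extensions, passes from an induced representation to the inducing one, and is preserved by twists \cite[\S2.2]{BLGGT}. Applying these facts in turn shows that $I(\rho)$, then $r(\rho)|_{\Gamma_M}$, and then $r(\rho)$ are automorphic. By (G1) and strong multiplicity one, the corresponding $\pi$ lies in $\cA$.

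Finally, a tangent vector to $Q[1/\ell]$ at $\rho$ is a class in $H^1(\Gamma_{L,S},\hg)$ which is crystalline above $\ell$. At the other places of $S$ we have $H^1=H^1_f$, by purity. So the class lies in $H^1_f(L,\hg)$. The representation $\hg$ is a direct summand of the extension of $\ad r(\rho)|_{\Gamma_M}$ to $\Gamma_L$ which appears in (G4). By Proposition~\ref{prop:glob}(2), the hypothesis of (G4) holds. Thus the tangent space is zero.
\end{proof}

\section{Projective sums of L-packets}\label{sec:aut}

We will deduce Theorem~\ref{thm:main} from the following stronger statement.

\begin{theorem}\label{thm:proj}
Let $D$ be a component of $\sX_{G,\Fl}$. There are an integer $e\geq1$ and a smooth $\cO[G(F)]$-module $P$ with the following properties.
\begin{enumerate}
\item If $K\subset G(F)$ is compact open and $J\subset K$ is open and normal, then $P^J$ is a finite projective $\cO[K/J]$-module.
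\item We have $P\otimes_\cO\Ql\cong\bigoplus_i\Pi_{\phi_{x_i}}$ for a finite list of tempered points $x_i$. For each component $C$, exactly $e\cdot m(C,D)$ terms of the list lie on $C$.
\end{enumerate}
\end{theorem}

Choose a closed point $x$ of $D$ lying on no other component, and apply Section~\ref{sec:galois} to it.

\subsection{Automorphic forms}

Let $V$ be the trivial representation of $\mathrm{Res}_{L/\bQ}\bG$, except for $\SO_{2n}$, where we let $V$ be the tensor product of the $n$th exterior powers of the standard representation over all embeddings of $L$. In each case $V$ is the sum of the irreducible representations with infinitesimal character $h$. Let $V_\cO$ be its standard lattice.

Choose a compact open subgroup $U=\prod_{u\neq v}U_u$ with $U_u$ hyperspecial for $u\notin S'$, preserving $V_\cO$ when $u\mid\ell$. For $u\in S'$, take $U_u$ torsion-free, and so small that $\Pi_{C_u}^{U_u}\neq0$ for each of the finitely many components $C_u$ whose closure contains $\ov\rho|_{\Gamma_{L_u}}$. For $\SO_{2n}$ we also take each $U_u$ stable under an outer automorphism. Let $\cS$ be the module of functions
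\[
f\colon\bG(L)\backslash\bG(\bA_L^\infty)\to V_\cO
\]
which are smooth under $G(F)$ and satisfy $f(gy)=y_\ell^{-1}f(g)$ for $y\in U$.

Each group $\bG(L)\cap gUKg^{-1}$ is finite and torsion-free, hence trivial. So $UK$ acts freely on $\bG(L)\backslash\bG(\bA_L^\infty)$, with finitely many orbits. It follows that $\cS^J$ is finite and free over $\cO[K/J]$.

For $u\in S_\ell$ with residue cardinality $q_u$, let $T_{u,i}$ be the spherical Hecke operator whose Satake transform is $q_u^{h_1+\dots+h_i}$ times the character of the $i$th exterior power of the standard representation of $\hG$.

\begin{lemma}\label{lem:hecke}
The operators $T_{u,i}$ preserve $\cS$. If $\pi$ is as in Section~\ref{ss:def} and is unramified at $u$, then $r_\pi$ is ordinary at $u$ if and only if the eigenvalues of $T_{u,1},\dots,T_{u,N}$ attached to $\pi_u$ are units.
\end{lemma}

\begin{proof}
Let $\varrho$ be the half-sum of the positive roots of $\bG_u$. If $\chi_\lambda$ is the irreducible character of $\hG$ of highest weight $\lambda$, then $q_u^{\langle\varrho,\lambda\rangle}\chi_\lambda$ is the Satake transform of an integral combination of the double cosets of the weights $\lambda'\leq\lambda$ \cite[\S3]{Gro}. When $V$ is trivial, every weight $\lambda$ of the $i$th exterior power satisfies $\langle\varrho,\lambda\rangle\leq h_1+\dots+h_i$, which proves the first claim. For $\SO_{2n}$ the same inequality holds with $\min(i,N-i)$ to spare. This suffices, since these weights pair with the weights of the $n$th exterior power to give at most $\min(i,N-i)$ in absolute value.

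The eigenvalues are all units exactly when the Satake parameter of $\pi_u$ has eigenvalues with the valuations of the $q_u^{-h_i}$. By (G1), this says that the Newton and Hodge polygons of $r_\pi$ at $u$ coincide. Since the weights are distinct, this is equivalent to ordinarity.
\end{proof}

Let $P$ be the direct summand of $\cS$ cut out by two conditions. First, the $T_{u,i}$ with $u\in S_\ell$ are invertible. Second, the spherical Hecke operators outside $S$ which give the coefficients of the characteristic polynomials of Frobenius have the residual eigenvalues prescribed by $r(\ov\rho)$. All these operators commute with $G(F)$, so $P$ satisfies Theorem~\ref{thm:proj}(1).

We now recall the multiplicity formula for $\bG$, from \cite[Theorem 4.0.1]{Tai} in the symplectic and orthogonal cases, and from \cite[\S3.3 and Theorem 5.0.5]{KMSW} in the unitary case. The space $\cS\otimes\Ql$ decomposes according to Arthur parameters $\boxplus_j\pi_j[d_j]$ with infinitesimal character $h$, which determine the Satake parameters. If the parameter is a single cuspidal $\pi$, then its global component group is trivial, and every member of the product of the local packets occurs once. For $\SO_{2n}$, every member occurs twice, and the statement holds up to outer automorphism at each place. In that case we replace $P$ by the sum of $P$ and its outer twist at $v$.

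\begin{lemma}\label{lem:decomp}
Put $n(\phi,U_u)=\dim\Pi_\phi^{U_u}$, or half of this for $\SO_{2n}$. There is $c\in\{1,2\}$ such that
\[
P\otimes\Ql\cong\bigoplus_{\pi\in\cA}\Pi_{\phi(\pi_v)}^{\oplus n_\pi},\qquad n_\pi=c\prod_{u\in S'}n(\phi(\pi_u),U_u),
\]
where $\phi(\pi_u)$ is the tempered parameter for $\bG_u$ determined by $\pi_u$.
\end{lemma}

\begin{proof}
Since the $h_i$ are distinct, each $\pi_j$ in an Arthur parameter is regular algebraic up to twist. By (G1) the parameter has a Galois representation, which is reducible unless the parameter is a single cuspidal $\pi$. As $r(\ov\rho)$ is irreducible, only cuspidal parameters contribute to $P$. Their local components are tempered.

A tempered packet has a vector fixed by a given hyperspecial subgroup exactly when its parameter is unramified, and then it has just one line of such vectors. With Lemma~\ref{lem:hecke}, this shows that only $\pi\in\cA$ contribute, and gives the formula for their contributions.

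Conversely, every $\pi\in\cA$ is a parameter for $\bG$. Indeed, its archimedean parameters are multiplicity-free sums of irreducible self-dual (resp.\ conjugate self-dual) representations of sign $(-1)^w$. This determines the sign of $\pi$, by \cite[Theorem 1.4.2]{Art13} and \cite[Theorem 2.4.10]{Mok}. When $\hG$ is orthogonal, the central character of $\pi$ is quadratic, so it is determined by $\det r(\ov\rho)$.
\end{proof}

\subsection{Proof of the conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
It remains to prove (2). Let $\underline C=(C_u)_{u\in S'}$ be a tuple of generic components whose closures contain the local restrictions of $\ov\rho$. Such tuples exist by flatness. Let $R_{C_u}$ be the corresponding quotient of $R_u$, and put
\[
A=\Big(\widehat\bigotimes_{u\in S'}R_{C_u}\cotimes\widehat\bigotimes_{u\in S_\ell}R_u^{\mathrm{ord}}\Big)[[t_1,\dots,t_g]].
\]
This ring is flat and equidimensional of relative dimension $s-d$, with $s$ as in Lemma~\ref{lem:present}. The ring $(R_v\cotimes A)/(f_1,\dots,f_s)$ is a quotient of $Q$, so it is finite over $\cO$ with reduced generic fiber.

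By Lemma~\ref{lem:count} and Proposition~\ref{prop:points}, there is $e(\underline C)\geq1$ with the following property. For every $C$, exactly $e(\underline C)\,m(C,D)$ members of $\cA$ lie on $C$ at $v$ and on $C_u$ at each $u\in S'$.

By Lemma~\ref{lem:components}, each $\pi\in\cA$ lies on a unique component at each of these places, and $n_\pi$ depends only on $\underline C$. Call it $n(\underline C)$; it is positive by the choice of $U$. Lemma~\ref{lem:decomp} now gives (2) with $e=\sum_{\underline C}e(\underline C)\,n(\underline C)$.
\end{proof}

\begin{cor}\label{cor:bm}
Conjecture~\ref{conj} holds for classical groups. In particular, each $\Theta_D$ vanishes on the $\ell$-singular elements.
\end{cor}

\begin{proof}
Let $\sigma$ be a representation of $K/J$, with stable lattice $\sigma^\circ$. Since $P^J$ is projective, the free module $\Hom_K(P^J,\sigma^\circ)$ is compatible with reduction. So the coefficient of $[D]$ in $\spe(\cyc(\sigma))$ is
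\[
e^{-1}\dim\Hom_K(P^J,\sigma)=e^{-1}\dim\Hom_K(P^J,\sigma^\circ\otimes\Fl).
\]
By projectivity again, the right side is a nonnegative additive function of the modular representation. Since $\red$ is surjective, this gives the existence, uniqueness and effectivity of $\ov\cyc$. The last claim follows from Lemma~\ref{lem:span}.
\end{proof}

The next corollary includes the situation of Example~\ref{ex:sl}. For $\SL_N$, the representation $\Pi_\phi$ is the restriction of the representation of $\GL_N(F)$ attached to a tempered lift of $\phi$.

\begin{cor}\label{cor:sl}
Theorem~\ref{thm:proj} and Conjecture~\ref{conj} hold for $\SL_N$, even if $\ell$ divides $N$.
\end{cor}

\begin{proof}
Let $x$ be a closed point of $D$ lying on no other component. By Tate's theorem that $H^2(\Gamma_F,\Fl^\times)=0$, it lifts to a point $x'$ of $\sX_{\GL_N}$. Put $b=\dim H^2(\Gamma_F,k)$, so that $\dim H^1(\Gamma_F,k)=b+1$. Obstruction theory for the smooth central extension $\GL_N\to\PGL_N$ presents $R_{x'}$ over $R_x$ with $b+1$ generators and $b$ relations. The closed fiber is the mod $\ell$ deformation ring of the trivial character, which has dimension $1$. So the relations form a regular sequence on the closed fiber, and $R_{x'}$ is flat over $R_x$.

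Let $D'$ be a special component through $x'$. It dominates $D$, and each $C'$ with $D'\subset\ov{C'}$ dominates some $C$. Let $a$ be the multiplicity of $D'$ in the preimage of $D_{\mathrm{red}}$. Near $x'$, the preimage of $\ov C$ is flat over $\cO$ and generically reduced. Computing the multiplicity of $D'$ in its special fiber in two ways, as in \cite[Lemmas 2.3 and 2.6]{Cot}, gives
\[
\sum_{C'\mapsto C}m(C',D')=a\cdot m(C,D).
\]
So the restriction to $\SL_N(F)$ of the module $P$ attached to $D'$ satisfies (2). It satisfies (1) because a small open subgroup of the center of $\GL_N(F)$ acts trivially on $P$.
\end{proof}

\begin{remark}
The vanishing of $\Theta_D$ on $\ell$-singular elements is a statement about stable conjugacy classes. So the identity $\spe\circ\cyc=\ov\cyc\circ\red$ extends to every inner form of $G$ whose tempered packets satisfy the usual stable character identity with those of $G$.
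\end{remark}

\section{The kernel of specialization}\label{sec:converse}

Let $G$ be as in Theorem~\ref{thm:converse}. Let $F'$ be the quadratic extension in the unitary case, and $F'=F$ otherwise. Put $W=W_{F'}$, let $I$ be its inertia group, and let $I^\ell$ be the kernel of $I\to\bZ_\ell(1)$. We write $\tau^*$ for the dual of a representation $\tau$ of $W$, or for the conjugate dual in the unitary case, and ``self-dual'' refers to this operation. Parameters for $G$, up to outer automorphism for $\SO_{2n}$, are the $N$-dimensional self-dual representations of a certain sign $b$, with prescribed determinant when $\hG$ is orthogonal \cite[Theorem 8.1]{GGP}.

\subsection{Multisegments}

A \emph{segment} over $\bC$ or $\Fl$ is a pair $(\tau,a)$, where $a\geq1$ and $\tau$ is an irreducible smooth representation of $W$, bounded in the complex case. A \emph{multisegment} is a finite formal sum of segments. Its \emph{level} is the isomorphism class of $\bigoplus\tau^{\oplus a}|_{I^\ell}$. Since $I^\ell$ has pro-order prime to $\ell$, levels over the two fields may be identified. We identify complex multisegments with tempered parameters $\bigoplus\tau\boxtimes\mathrm{Sym}^{a-1}$.

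A self-dual multisegment can be written as
\[
\fm=\fm_0+\fn+\fn^*,
\]
where $\fm_0$ is the sum of the self-dual segments which occur an odd number of times. Its \emph{family} consists of the multisegments obtained by twisting the segments of $\fn$ by unramified characters, and those of $\fn^*$ by their inverses. There are finitely many families of each level.

Let $\cF$ be the set of complex families of dimension $N$. By Lemma~\ref{lem:components}, each component $C$ determines a family $\phi_C$. This identifies the components, up to outer automorphism, with a subset $\cF_G\subset\cF$. It consists of the families for which all segments of $\fm_0$ have sign $b$ and the determinant condition holds.

We next lift modular segments, in the manner of \cite[\S2.4.4]{CHT}. Let $\tau$ be irreducible over $\Fl$, and let $\xi$ be a constituent of $\tau|_{I^\ell}$, with stabilizers $W_\xi$ and $I_\xi$. Then $\tau=\Ind_{W_\xi}^W\tau_\xi$, where $\tau_\xi$ is the $\xi$-isotypic part. Irreducible projective representations of $W_\xi/I^\ell\cong\bZ_\ell\rtimes\bZ$ in characteristic $\ell$ are one-dimensional, so $\tau_\xi|_{I^\ell}=\xi$.

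The dimension of $\xi$ is prime to $\ell$, and $I^\ell$ has no invariants in $\ad^0\tau_\xi$, so all cohomology of $\ad^0\tau_\xi$ vanishes. Hence $\tau_\xi$ has a unique lift with Teichm\"uller determinant, and this lift has finite image. Let $[\tau]$ be its induction to $W$. The operation $\tau\mapsto[\tau]$ commutes with $*$ and with unramified twists, and we extend it to multisegments.

Each irreducible constituent of $[\tau]|_I$ is induced from the unique extension of some $\xi$ to $I_\xi$ whose determinant has order prime to $\ell$. It has irreducible reduction, and two such constituents are either isomorphic or disjoint on $I^\ell$. Consequently:
\begin{equation}\label{eq:ss}
\text{every $I$-stable lattice in a direct sum of such constituents has semisimple reduction.}
\end{equation}
Below, $\rad^j$ denotes the radical filtration of a modular representation restricted to $I$. It is stable under $W$.

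\begin{lemma}\label{lem:lattice}
For each modular segment $(\tau,a)$ there is a $W$-lattice $\Lambda$ with parameter $([\tau],a)$ such that
\[
\rad^j\ov\Lambda/\rad^{j+1}\ov\Lambda\cong\tau\otimes\ov\eps^{\,j+(1-a)/2}\qquad(0\leq j<a).
\]
The lattice $\Lambda^*$ has the same property for $(\tau^*,a)$. If $\tau$ is self-dual, we may choose $\Lambda$ with a perfect self-duality.
\end{lemma}

\begin{proof}
First take $\tau=1$, over any finite extension of $F$ with residue cardinality $q_1$. Let $s$ generate the maximal pro-$\ell$ quotient of inertia, whose completed group ring is $\cO[[z]]$ with $z=s^{1/2}-s^{-1/2}$. Let $\varphi$ and $\dagger$ be the automorphisms $s\mapsto s^{q_1}$ and $s\mapsto s^{-1}$. On $\Lambda_a=\cO[[z]]/z^a$, let $s$ act by multiplication, and let an arithmetic Frobenius act by
\[
f\mapsto q_1^{1/2}\,(\varphi(z)/z)^{-a/2}\,\varphi(f).
\]
Here $\varphi(z)/z$ is a $\dagger$-invariant unit with constant term $q_1$. The filtration by powers of $z$ has graded pieces $\eps^{j+(1-a)/2}$, and it reduces to the radical filtration. The pairing
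\[
\langle f,g\rangle=\operatorname{Res}_{z=0}\Big(f\,g^\dagger z^{-a}\,\frac{ds}s\Big)
\]
is perfect of sign $(-1)^{a-1}$. It is invariant because residues are invariant under $\varphi$.

In general let $T=\bigoplus_\xi T_\xi$ be a lattice in $[\tau]$, and put $\Lambda=\Ind_{W_\xi}^W(T_\xi\otimes\Lambda_a)$. By Clifford theory, $Y\mapsto\Ind_{I_\xi}^I(\ov T_\xi\otimes Y)$ is an equivalence from the modular representations of $I_\xi/I^\ell$ onto a block of $I$. This gives the radical filtrations of $\ov\Lambda$ and $\ov\Lambda{}^*$.

Suppose that $\tau$ is self-dual. Then $T$ has a perfect self-duality, since its reduction is irreducible. If $F'=F$, put $\wt T=T$; it is the orthogonal sum of the blocks $T_\xi+T_{\xi^\vee}$. In the unitary case, the self-duality amounts to an action of $W_F$ on $\wt T=T\oplus T^\vee$ which preserves a hyperbolic pairing, with $W_F-W$ exchanging the summands; here the blocks are $T_\xi\oplus T_\xi^\vee$. In both cases $W_F$ permutes the blocks transitively, and the stabilizer $W_1$ of a block $T_1$ contains $W_\xi$ with index at most $2$.

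Since $\ell$ is odd, the inertia groups of $W_1$ and $W_\xi$ have the same maximal pro-$\ell$ quotient. So we may use the lattice $\Lambda_a$ for $W_1$ in the construction above. Then $\Ind_{W_1}^{W_F}(T_1\otimes\Lambda_a)$ has a perfect pairing, and it equals $\Lambda$ (resp.\ $\Lambda\oplus\Lambda^\vee$).
\end{proof}

For a self-dual modular multisegment, put $\Lambda(\fm)=\Lambda(\fm_0)\oplus\Lambda(\fn)\oplus\Lambda(\fn)^*$, using sums of these lattices. Put also
\[
\delta(\fm)=\sum_{(\tau,a)\in\fm}\binom a2\dim\tau=\sum_{j\geq1}\dim\rad^j\ov\Lambda(\fm).
\]

\begin{lemma}\label{lem:triangular}
Let $\fm$ and $\fm'=\fm_0'+\fn'+\fn'^*$ be self-dual modular multisegments. Let $Y$ be a $W$-lattice whose parameter is obtained from $[\fm']$ by twisting the segments of $[\fn']$ by arbitrary unramified characters and their duals by the inverses. If $\ov Y\cong\ov\Lambda(\fm)$, then $\delta(\fm)\leq\delta(\fm')$. If equality holds, then $\fm$ and $\fm'$ lie in the same family.
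\end{lemma}

\begin{proof}
Let $\mathsf N$ be the monodromy operator, and put $Y^j=Y\cap\operatorname{im}\mathsf N^j$. By \eqref{eq:ss}, inertia acts semisimply on the reduction of $Y^j/Y^{j+1}$. Therefore $\rad^j\ov Y\subset\ov{Y^j}$. Summing dimensions over $j\geq1$ gives the inequality.

If equality holds, the two filtrations coincide. The twisting characters are integral, so the twisted parameter reduces to a multisegment $\fm''$ in the family of $\fm'$. Comparing $j$th graded pieces gives
\[
\sum_{(\tau,a)\in\fm,\ a>j}\tau\otimes\ov\eps^{\,(1-a)/2}=\sum_{(\tau,a)\in\fm'',\ a>j}\tau\otimes\ov\eps^{\,(1-a)/2}
\]
in the Grothendieck group, for every $j\geq0$. Taking successive differences, we find $\fm=\fm''$.
\end{proof}

\subsection{Twisted characters}

Let $\theta$ be the pinned involution of $\GL_N(F')$ which induces $*$ on parameters. Let $G_N^+=\GL_N(F')\rtimes\langle\theta\rangle$, and let $\wt G_N$ be its nontrivial coset. For a self-dual tempered parameter $\phi$, let $\wt\Theta_\phi$ be the character on $\wt G_N$ of the Whittaker-normalized extension of the corresponding representation $\pi_\phi$. We use the following facts. The factors of $2$ caused by our convention for $\SO_{2n}$ are absorbed into the transfer.

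\begin{enumerate}[label=(T\arabic*)]
\item Suppose that $\phi=\phi_1\oplus\phi_2$, where $\phi_1$ and $\phi_2$ have signs $b$ and $-b$. After twisting by fixed characters of finite order, the $\phi_i$ are parameters for classical groups $G_i$. The product $G_1\times G_2$ is a twisted endoscopic group, and $\wt\Theta_\phi$ is the transfer of $\tr\Pi_{\phi_1}\otimes\tr\Pi_{\phi_2}$ \cite[Theorem 2.2.1]{Art13}, \cite[Theorem 3.2.1]{Mok}. (If a factor is a split $\SO_2$, this follows by parabolic descent.)

\item If $\gamma$ is a norm of $\wt\gamma\in\wt G_N$, then $\gamma$ and $\wt\gamma^2$ have the same eigenvalues, up to signs and up to eigenvalues $\pm1$ \cite[\S1.9]{Wal10}. Since $\ell$ is odd, $\gamma$ is compact (resp.\ $\ell$-regular) if and only if $\wt\gamma$ is. So transfer commutes with multiplication by the characteristic functions of these sets.

\item A test function on $G(F)$ which is killed by all the tempered characters $\tr\Pi_\phi$ has vanishing stable orbital integrals \cite[Theorems 6.1 and 6.2]{Art96}, \cite[\S2.2]{Art13}, \cite{Mok}. For $\SO_{2n}$ one assumes that its stable orbital integrals are invariant under the outer automorphism, as they are for a transfer from $\wt G_N$.
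\end{enumerate}

By (T1), (T2) and Lemma~\ref{lem:components}, the restriction of $\wt\Theta_\phi$ to compact elements depends only on the family of $\phi$. Let $\bC[\cF]$ be the vector space with basis $\cF$. We obtain a linear map $y\mapsto\wt\Theta_y$ from $\bC[\cF]$ to distributions on the compact elements of $\wt G_N$. The next lemma shows that it is injective.

\begin{lemma}\label{lem:pw}
For each $\phi\in\cF$ there is a test function $\wt f_\phi$ on $\wt G_N$, supported on compact elements, on which $\wt\Theta_{\phi'}$ takes the value $1$ if $\phi'=\phi$ and $0$ otherwise.
\end{lemma}

\begin{proof}
The prescribed values are constant along unramified twists of tempered inducing data, because induction preserves the Whittaker normalization. So the twisted Paley--Wiener theorem (\cite{HL}, in the tempered form of \cite[\S6.1]{Wal12}) gives a function $\wt f$ with these traces.

Let $M^+=M\rtimes\langle\theta\rangle$ come from a standard $\theta$-stable Levi subgroup, and let $M^+\to\bZ^r$ be its maximal free abelian quotient. The tempered traces of the constant term of $\wt f$ are invariant under twisting by unitary characters of $\bZ^r$. By Fourier inversion and the spectral density theorem \cite{HL}, the orbital integrals of this constant term vanish outside the kernel of $M^+\to\bZ^r$. An elliptic element of $M\theta$ in that kernel is compact. Every strongly regular element is conjugate to an elliptic element of some $M\theta$, so the orbital integrals of $\wt f$ vanish at noncompact elements. We may therefore replace $\wt f$ by its restriction to the compact elements.
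\end{proof}

We also need the modular classification for $\GL_N(F')$. Vign\'eras \cite{Vig01} matched supercuspidal representations with irreducible representations of $W$, compatibly with reduction modulo $\ell$. With this identification, the irreducible $\Fl$-representations are the $Z(\fm)$, indexed bijectively by modular multisegments of dimension $N$ (\cite[\S V.9]{Vig98}, \cite[\S9]{MS}). We have $\theta Z(\fm)\cong Z(\fm^*)$. The product $Z(\fm_1)\times\dots\times Z(\fm_r)$ contains $Z(\sum\fm_i)$ exactly once. Its other constituents have the same supercuspidal support, and a strictly smaller partition of highest derivatives.

\begin{lemma}\label{lem:upper}
Fix a level. The distributions $\reg\wt\Theta_\phi$, for $\phi\in\cF$ of this level, span a space whose dimension is at most the number of modular families of this level.
\end{lemma}

\begin{proof}
Consider pairs $(\wt\gamma,J)$, where $\wt\gamma\in\wt G_N$ is $\ell$-regular and $J\subset\GL_N(F')$ is an open pro-$p$ subgroup normalized by $\wt\gamma$. For an $\Fl$-representation $\pi$ of $G_N^+$ of finite length, let $\beta_\pi(\wt\gamma,J)$ be the Brauer trace of $\wt\gamma$ on $\pi^J$. This is additive in $\pi$.

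Choose $\phi$ within its family so that $\phi(W)$ is finite. Then $\pi_\phi$ has a $G_N^+$-stable lattice, whose reduction $\ov\pi$ has finite length \cite[II.4--II.5]{Vig96} and constituents of the given level. The value of $\wt\Theta_\phi$ on the normalized characteristic function of $\wt\gamma J$ is $\beta_{\ov\pi}(\wt\gamma,J)$. These functions span the test functions supported on $\ell$-regular elements. So it suffices to bound the span of the $\beta_\pi$ for irreducible $\pi$ of the given level.

If $\pi$ is induced from $\GL_N(F')$, then $\beta_\pi=0$. Otherwise $\pi$ is one of the two extensions of some $Z(\fm)$ with $\fm$ self-dual, and these have opposite functions $\beta$. Write $\fm=\fm_0+\fn+\fn^*$, and let $\fn_1,\dots,\fn_r$ be the segments of $\fn$. An extension of $Z(\fm_0)$ makes
\[
X(\fm)=Z(\fn_1)\times\dots\times Z(\fn_r)\times Z(\fm_0)\times Z(\fn_r^*)\times\dots\times Z(\fn_1^*)
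\]
into a representation of $G_N^+$, induced from $M^+$ for a $\theta$-stable parabolic. By induction on the partition, the $\beta_{X(\fm)}$ span the same space as the $\beta_\pi$.

Moving $\fm$ in its family twists the inducing representation by a character of $M^+\to\bZ^r$. This does not change the restriction of $X(\fm)$ to a compact subgroup. So one function $\beta_{X(\fm)}$ for each family suffices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}\label{ss:converse}

For a component $D$ of $\sX_{G,\Fl}$, put
\[
y_D=\sum_Cm(C,D)\,\phi_C\in\bC[\cF_G].
\]

\begin{prop}\label{prop:regular-part}
If $\phi\in\cF_G$, then $\reg\wt\Theta_\phi$ is a finite linear combination of the $\wt\Theta_{y_D}$.
\end{prop}

\begin{proof}
Let $\fm$ run over representatives of the modular families with the level of $\phi$. Write $\fm=\fm_1+\fm_2$, where $\fm_2$ consists of the segments of $\fm_0$ whose lifts have sign $-b$. By Lemma~\ref{lem:lattice}, the lattices $\Lambda(\fm_1)$ and $\Lambda(\fm_2)$ have perfect self-dualities of signs $b$ and $-b$. They define $\Zl$-points $x_i$ of $\sX_{G_i}$, with $G_i$ as in (T1).

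The generic fiber of $x_i$ is tempered, so it lies on a unique component. Let $D_i$ be a special component which lies in the closure of that component and contains $\ov x_i$. Put
\[
y_\fm=\sum_{C_1,C_2}m(C_1,D_1)\,m(C_2,D_2)\,(\phi_{C_1}\oplus\phi_{C_2})\in\bC[\cF].
\]
The restriction to $I^\ell$ is locally constant on the moduli space, so every term has the level of $\fm$. The distribution $\wt\Theta_{y_\fm}$ is the transfer of $\Theta_{D_1}\otimes\Theta_{D_2}$. By Corollary~\ref{cor:bm} and (T2), it is supported on $\ell$-regular elements.

Let $a(\fm,\fm')$ be the coefficient in $y_\fm$ of the family of $[\fm']$. By construction $a(\fm,\fm)>0$. Suppose that $a(\fm,\fm')\neq0$, and let $(C_1,C_2)$ contribute to it. Since $\ov C_i$ is flat and contains $\ov x_i$, we can lift $\ov x_i$ to a $\Zl$-point with generic fiber in $C_i^\circ$. The sum of these two lifts is a lattice $Y$ as in Lemma~\ref{lem:triangular}. Thus $\fm'=\fm$ or $\delta(\fm')>\delta(\fm)$. So the matrix $a$ is triangular and invertible, as is every principal submatrix.

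By Lemma~\ref{lem:pw}, the $\wt\Theta_{y_\fm}$ are therefore linearly independent. They lie in the space of Lemma~\ref{lem:upper}, so they form a basis of it. Hence $\reg\wt\Theta_\phi=\wt\Theta_y$ for some $y$ in the span of the $y_\fm$.

We claim that $y\in\bC[\cF_G]$. If $\phi'\notin\cF_G$, then the transfer of $\wt f_{\phi'}$ to $G$ is killed by all tempered stable characters. Its stable orbital integrals vanish by (T3), and by (T2) the same holds for the transfer of $\reg\wt f_{\phi'}$. The coefficient of $\phi'$ in $y$ is $\wt\Theta_\phi(\reg\wt f_{\phi'})$, which is therefore zero.

If $[\fm]$ belongs to $\cF_G$, then $G_1=G$ and $G_2$ is trivial, so $y_\fm=y_{D_1}$. Subtract from $y$ a combination of these elements so as to kill the coefficients of all $[\fm']$ in $\cF_G$. The remainder lies in $\bC[\cF_G]$, so its coefficient at every $[\fm']$ is zero. It also lies in the span of the $y_\fm$, so it vanishes by the invertibility of $a$.
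\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Write $Z=\sum_Cz(\phi_C)[C]$, where $z$ is a finitely supported function on $\cF_G$. Put $\wt f=\sum_\phi z(\phi)\wt f_\phi$, and let $f$ be a transfer of $\wt f$ to $G(F)$. By (T2), we may take $f$ supported on compact elements. By (T1) we have $Z=\sum_C\Theta_C(f)[C]$. Lemma~\ref{lem:span} and \eqref{eq:cyc} show that $Z$ is a complex linear combination of the integral cycles $\cyc(\sigma)$, and hence a rational one. This proves (1).

In (2), the ``if'' direction is Corollary~\ref{cor:bm}. Conversely, suppose that $\spe(Z)=0$. The coefficient of $[D]$ in $\spe(Z)$ is $\wt\Theta_{y_D}(\wt f)$. So Proposition~\ref{prop:regular-part} gives
\[
\Theta_C(\reg f)=\wt\Theta_{\phi_C}(\reg\wt f)=0
\]
for every $C$. We may therefore replace $f$ by $f-\reg f$, which is supported on $\ell$-singular elements. The second assertion of Lemma~\ref{lem:span} completes the proof.
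\end{proof}

\begin{cor}\label{cor:brauer}
Let $G$ be as in Theorem~\ref{thm:converse}, and not $\SO_{2n}$. Let $\ov\sigma_i\in\ov R(K_i)$ be finitely many classes, and let $\beta_i$ be the Brauer character of $\ov\sigma_i^\vee$, extended by zero to $G(F)$. Then $\sum_i\ov\cyc(\ov\sigma_i)=0$ if and only if all stable orbital integrals of $f=\sum_i\vol(K_i)^{-1}\beta_i$ vanish.
\end{cor}

\begin{proof}
By \eqref{eq:cyc} and Corollary~\ref{cor:bm}, we have $\sum_i\ov\cyc(\ov\sigma_i)=\sum_D\Theta_D(f)[D]$. Since $\Theta_D$ is stable, this proves one direction.

Conversely, if the sum vanishes, then $\sum_C\Theta_C(f)[C]$ lies in $\ker(\spe)\otimes\bC$. By Theorem~\ref{thm:converse}, there is $f'$ supported on $\ell$-singular elements with $\Theta_C(f')=\Theta_C(f)$ for all $C$. By (T3), $f$ and $f'$ have the same stable orbital integrals. No stable class meets both supports, so these integrals vanish.
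\end{proof}

\begin{remark}
The hypothesis $\ell\neq2$ is used in many places above. For instance, in characteristic $2$ the standard representation of $\SO_{2n+1}$ is reducible, and the sign of a self-duality is not determined by its reduction. We nevertheless expect Conjecture~\ref{conj} to hold for $\ell=2$. For $\SL_2$ and $\PGL_2$, the relations it predicts from characters of an Iwahori subgroup agree with the multiplicities in \cite[Example 1.7]{Cot}.
\end{remark}

\end{document}
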